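\documentclass{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\O}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\wt}{\widetilde}
\newcommand{\Ainf}{\mathbb A_{\inf}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\proet}{\mathrm{pro\acute et}}
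\newcommand{\tf}{[\tfrac1p]}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}

\begin{document}
\title{Flat connections on simply connected rigid varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth proper rigid space over a $p$-adic field that has a strictly semistable formal model with projective special fibre. We prove that if $X$ is geometrically simply connected, then every vector bundle with integrable connection on $X$ is trivial. This extends the theorem of Malcev and Grothendieck to rigid spaces that need not be algebraic. More generally, we show that every integrable connection on such a space, simply connected or not, degenerates to a Higgs bundle that comes from a representation of the \'etale fundamental group. The proof rests on a contraction property of Frobenius on logarithmic prismatic crystals.
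\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $K$ be a finite extension of $\Q_p$ and let $C$ be its completed algebraic closure. We say that a rigid space $X$ over $K$ has \emph{projective semistable reduction} if it is the generic fibre of a strictly semistable formal $\O_K$-scheme whose special fibre is projective. Such an $X$ is smooth and proper. It need not be algebraic, because ample line bundles need not lift from the special fibre: a very general formal lift of a K3 surface is an example.

\begin{Theorem}\label{t:main}
Let $X$ be a geometrically connected rigid space over $K$ with projective semistable reduction. If the \'etale fundamental group $\pi_1(X_C)$ is trivial, then every vector bundle with integrable connection on $X$ is trivial.

More precisely, if $\pi_1(X_C)$ has no non-trivial continuous representation on $C^r$, then every vector bundle of rank $r$ with integrable connection on $X$ is isomorphic to $(\O_X,d)^{r}$.
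\end{Theorem}

We impose no convergence condition on the connection, and no condition relating $p$ to the rank, the dimension or the ramification of $K$.

For algebraic $X$, the first statement is the theorem of Malcev and Grothendieck \cite{Gro}. Its proof embeds the base field into the complex numbers, passes to the monodromy representation, and uses that finitely generated linear groups are residually finite. A non-algebraic $X$ has no underlying complex manifold, so we need a different way to produce representations from connections.

\subsection{Connections and representations}
This is provided by $p$-adic non-abelian Hodge theory. By Heuer's correspondence \cite[Thm.~5.1]{Heu}, Higgs bundles on $X_C$ are equivalent to pro-\'etale vector bundles, and the latter contain the continuous representations of $\pi_1(X_C)$ as a full subcategory. We only need nilpotent Higgs fields, for which the exponential in this correspondence is a polynomial. Let $\nu\colon X_{C,\proet}\to X$ be the natural map, and let $L_{\mathbb X}$ be the Higgs--Tate torsor of the canonical lift $\mathbb X=X\otimes_K\mathrm B_{\dR}^+/\xi^2$ \cite[Def.~2.12]{Heu}. We use the generator $\xi$ fixed in \S\ref{s:setup} to regard it as a torsor under $\nu^*T_X$. For a coherent sheaf $N$ on $X$ with nilpotent Higgs field $\theta\colon N\to N\otimes\Omega^1_X$, we let $v\in\nu^*T_X$ act on $\nu^*N$ by $\exp\langle\theta,v\rangle$ and set
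\[V(N,\theta):=L_{\mathbb X}\times^{\nu^*T_X}\nu^*N.\]
We say that $(N,\theta)$ \emph{comes from a representation} if $N$ is locally free and $V(N,\theta)$ is the pro-\'etale vector bundle of a continuous representation of $\pi_1(X_C)$ over $C$.

\begin{Theorem}\label{t:filtration}
Let $X$ be a geometrically connected rigid space over $K$ with projective semistable reduction. Then every vector bundle with integrable connection on $X$ has a Griffiths transverse filtration by subbundles whose graded Higgs bundle comes from a representation.
\end{Theorem}

We deduce this from the following criterion. Degrees and Chern numbers are computed on the special fibre, see Definition~\ref{d:chern}.

\begin{Theorem}\label{t:higgs}
Let $X$ be as in Theorem~\ref{t:filtration}. Then every torsionfree semistable nilpotent Higgs sheaf on $X$ with vanishing Chern numbers comes from a representation.
\end{Theorem}

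This is only a partial answer to \cite[Question~1.3]{Heu}, which asks for the essential image of the representations on any smooth proper rigid space. We do not treat Higgs fields that are not nilpotent, nor larger base fields, nor spaces without projective semistable reduction.

\subsection{Comparison to previous results}
In characteristic $p$, the analogue of the Malcev--Grothendieck theorem for stratified bundles is due to Esnault--Mehta \cite{EM}. The analogue for isocrystals was conjectured by de Jong and studied by Esnault--Shiho \cite{ES}. These concern the special fibre. In contrast, a connection on $X$ with small radius of convergence defines no isocrystal, and the covers of $X$ that we construct may be wildly ramified along the special fibre.

For curves, Faltings asked whether semistable Higgs bundles of degree zero come from representations \cite[\S5]{Fal}. Xu--Zhu \cite{XZ} prove this in rank two for non-zero nilpotent fields, after a suitable change of the lift. For zero Higgs field, Deninger--Werner \cite{DW1,DW2} and, on rigid spaces, W\"urthen \cite{Wur} construct representations from bundles that are assumed to have numerically flat reduction. The particular difficulty in our setting is that $X$ may contain no curves, so that one cannot argue by restriction.

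Our method adapts several known ideas. The use of Frobenius periodicity over a finite field goes back to Lange--Stuhler \cite{LS}. Alternating Frobenius pullback with a return to semistability is the principle of the Higgs--de Rham flow of Lan--Sheng--Zuo \cite{LSZ} and Langer \cite{Lan14}. We use Langton's elementary modifications \cite{Lgt}, which Li \cite{Li} brought to rigid spaces with projective reduction. The filtration in Theorem~\ref{t:filtration} is Simpson's \cite{Sim}.

\subsection{Strategy}
A nilpotent Higgs sheaf defines a log prismatic crystal $\cE_0$ on the Hodge--Tate divisor of the Breuil--Kisin prism $W(k)[[u]]$, where $k$ is the residue field of $K$. After a modification, $\cE_0/u$ is semistable. Frobenius pullback can destroy semistability. Our main technical result, Proposition~\ref{p:bounded}, says that a modification of \emph{uniformly bounded} size restores it. We thus obtain crystals with semistable reduction such that
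\[u^c\varphi^*\cE_n\subseteq\cE_{n+1}\subseteq\varphi^*\cE_n.\]
The reason for the bound is that a subobject of $\varphi^*\cE_n/u$ which lifts far enough in the $u$-direction descends along Frobenius.

One step of this process turns a congruence modulo $u^M$ into a congruence modulo $u^{pM-c}$, so for large $M$ it is a contraction. Since $k$ is finite, only finitely many crystals occur modulo $u^M$. We can therefore make the sequence converge to a periodic one. The limit is an \'etale $\varphi$-module, which defines a finite \'etale cover of $X_C$. On this cover, $V(N,\theta)$ has a lattice that is trivial modulo a small power of $p$, and this suffices to construct the representation.

\section{Crystals on a semistable formal scheme}

\subsection{Setup}\label{s:setup}
Throughout, $\fX$ is a strictly semistable formal $\O_K$-scheme with geometrically connected generic fibre $X$ of dimension $d\geq1$, and $H$ is an ample line bundle on the special fibre $X_0$. The letter $Z$ denotes irreducible components of $X_0$. We write $\Omega$ for the vector bundle of relative logarithmic differentials on $\fX$, and $F$ for the absolute Frobenius.

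Let $\pi\in K$ be a uniformiser. Set $\fS=W(k)[[u]]$ with $\varphi(u)=u^p$. Let $\xi\in\fS$ be the monic Eisenstein polynomial of $\pi$, of degree $e$. Our coefficient rings are
\[\Lambda_n:=\fS/\varphi^n(\xi)\quad(n\geq0),\qquad\Lambda_\infty:=k[[u]].\]
These are discrete valuation rings with uniformiser $u$. We have $\Lambda_0=\O_K$, and $\Lambda_n/u^M=k[u]/u^M$ for $M\leq ep^n$.

A \emph{chart} is an affine open $\Spf R\subseteq\fX$ with an \'etale map to
\[\Spf\O_K\langle x_0,\dots,x_s,x_{s+1}^{\pm1},\dots,x_d^{\pm1}\rangle/(x_0\cdots x_s-\pi)\]
such that $x_0,\dots,x_s$ are local equations of distinct components of $X_0$. Replacing $\O_K$ by $\fS$ and $\pi$ by $u$ defines a lift $\wt R$ of $R$. It is regular, and $\varphi(x_i)=x_i^p$ defines a finite flat Frobenius lift on it. Let $\partial_1,\dots,\partial_d$ be the logarithmic derivations of $\wt R$ over $\fS$ dual to $d\log x_1,\dots,d\log x_d$.

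The ring $\wt R$ is an object of Koshikawa's log prismatic site of $\fX$ over $(\fS,(\xi),u^{\mathbb N})$. We use the following standard description of products in this site. See \cite[\S\S3--4]{Kos} and \cite[Prop.~3.13]{BS} for (P1), and \cite{Tia} for (P2); compare also \cite{BL,MW}.
\begin{enumerate}
\item[(P1)] The product of finitely many charts exists. Its ring of functions $B$ is $(p,u)$-completely flat over each factor, and faithfully so over the intersection of the charts.
\item[(P2)] Let $D$ be the completed prismatic envelope $\fS[z^{\pm1}]\{t\}$, where $\varphi(z)=z^p$ and $t=(z-1)/\xi$. Then $D/\xi$ is the completed divided power polynomial algebra over $\O_K$ in $t$. The product of a chart with itself is $B=\wt R\widehat\otimes_{\fS}D^{\widehat\otimes d}$, where the second structure map sends $x_i$ to $x_i(1+\xi t_i)$ for $1\leq i\leq d$.
\end{enumerate}

\begin{Definition}
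Let $\Lambda$ be one of the rings above. A \emph{$\Lambda$-crystal} consists of a finite $\wt R\otimes_\fS\Lambda$-module for each chart, together with isomorphisms between their base changes to the products of two charts that satisfy the cocycle condition.
\end{Definition}

By flat descent, it suffices to give these data on a finite cover by charts. By (P1) and \cite[0912]{SP}, crystals form an abelian category in which exactness is checked on charts. Frobenius defines exact functors $\varphi^*$ from $\Lambda_n$-crystals to $\Lambda_{n+1}$-crystals, and from $\Lambda_\infty$-crystals to themselves. The local equations of a component $Z$ generate an invertible ideal $\cJ_Z$ that is a crystal, and $\prod_Z\cJ_Z=(u)$.

We call a crystal \emph{torsion} if it is killed by a power of $u$. All structure maps to $B/(p,u)$ agree with the given map to $X_0$. Hence torsion crystals can be localised on $X_0$. In particular, sections with support in a closed subset form a subcrystal, and subcrystals extend from open subsets by saturation.

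By (P2), the crystals killed by $u$ are the coherent sheaves on a gerbe over $X_0$ banded by the divided power hull of $\Omega^\vee$. On a chart, their descent datum is
\begin{equation}\label{eq:strat}
m\mapsto\sum_{a\in\mathbb N^d}\theta^a(m)\,t^{[a]}
\end{equation}
for a nilpotent Higgs field $\theta=\sum\theta_i\,d\log x_i$. The crystals with $\theta=0$ are the coherent sheaves on $X_0$. The iterated kernels of $\theta$ define a finite filtration whose graded pieces $G_1,G_2,\dots$ are coherent sheaves on $X_0$, and $\theta$ induces injections
\begin{equation}\label{eq:pieces}
G_{i+1}\hookrightarrow G_i\otimes\Omega.
\end{equation}

\subsection{Degrees and Chern numbers}
By d\'evissage, the Hilbert polynomial with respect to $H$ extends to an additive invariant $P(T)$ of torsion crystals. We write
\[P(T)(m)=a_0(T)\frac{m^d}{d!}+a_1(T)\frac{m^{d-1}}{(d-1)!}+\dots\]
and set $\rk T=a_0(T)/a_0(\O_{X_0})$ and $\deg T=a_1(T)-\rk T\cdot a_1(\O_{X_0})$. Degrees lie in a discrete subgroup of $\Q$. If $\rk T=0$, then $\deg T$ is a non-negative integer, and it vanishes exactly if $T$ is supported in codimension $\geq2$ in $X_0$. The degrees of the quotients of a fixed $T$ are bounded below, because this holds for coherent sheaves \cite[\S1.7]{HL}.

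\begin{Definition}
A \emph{lattice} is a $u$-torsionfree crystal $\cE$ such that $\cE/u$ is pure of dimension $d$. A pure crystal of degree $0$ killed by $u$ is \emph{semistable} if all of its subcrystals have degree $\leq0$.
\end{Definition}

A lattice is torsionfree on charts and has depth $\geq2$ at all non-generic points of $X_0$. It is therefore free at all points of codimension $\leq1$ in $X_0$. Since $\varphi$ is finite flat, $\varphi^*$ preserves lattices. If $\cE'\subseteq\cE$ are $u$-torsionfree crystals with torsion quotient, the snake lemma gives
\begin{equation}\label{eq:indep}
P(\cE'/u)=P(\cE/u).
\end{equation}

Any coherent sheaf $\cN$ on $\fX$ defines a $\Lambda_0$-crystal with trivial descent datum. If $\cN$ is $\pi$-torsionfree, then $\cN/\pi$ is a perfect complex on $X_0$, because $\fX$ is regular.

\begin{Lemma}\label{l:RR}
For $\pi$-torsionfree $\cN$ and all $n\geq0$, we have
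\[P(\varphi^{n*}\cN/u)(m)=\sum_ip^{ni}\int\ch_i(\cN/\pi)\,e^{mH}\cap\Td(X_0).\]
\end{Lemma}
\begin{proof}
Number the components $Z_1,Z_2,\dots$ and let $L_j$ be the line bundle on $Z_j$ defined by $\cJ_{Z_1}\cdots\cJ_{Z_{j-1}}$. It does not depend on $\Lambda$. Then $\varphi^{n*}\cN/u$ has a filtration with graded pieces $F^{n*}(\cN|_{Z_j})\otimes L_j$. The perfect complex $LF^{n*}(\cN/\pi)$ has a filtration with the same pieces. The claim follows from Riemann--Roch \cite[Cor.~18.3.1]{Ful}, since $F^*$ multiplies $\ch_i$ by $p^i$.
\end{proof}

\begin{Definition}\label{d:chern}
Let $N$ be a coherent sheaf on $X$ with a $\pi$-torsionfree coherent model $\cN$ on $\fX$. We set $\deg N:=\deg\cN/\pi$. We say that $N$ has \emph{vanishing Chern numbers} if
\[\int\ch_i(\cN/\pi)\,H^j\cap\Td(X_0)=0\quad\text{for all }i\geq1,\ j\geq0.\]
A torsionfree Higgs sheaf of degree $0$ is \emph{semistable} if all subsheaves that are stable under the Higgs field have degree $\leq0$.
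\end{Definition}

By \eqref{eq:indep} and Lemma~\ref{l:RR}, these numbers do not depend on $\cN$. They are additive in exact sequences. If they vanish and $N$ has rank $r$, then $P(\varphi^{n*}\cN/u)=rP(\O_{X_0})$ for all $n$, and in particular $\deg N=0$.

\subsection{Boundedness}

\begin{Proposition}\label{p:finite}
Fix $r$ and $M$. Up to isomorphism, there are only finitely many crystals $T$ that are flat over $k[u]/u^M$ and for which $T/u$ is semistable with Hilbert polynomial $rP(\O_{X_0})$.
\end{Proposition}
\begin{proof}
Let $G_i$ be the graded pieces of $T/u$. The sheaf $G_1$ is a subcrystal, so it is pure and its subsheaves have slope $\leq0$. Choose a locally split embedding of $\Omega|_{X_0}$ into a sum of copies of a power of $H$. By \eqref{eq:pieces}, each $G_i$ is pure, and its maximal slope is bounded in terms of $i$. At most $a_0(T/u)$ of the $G_i$ are non-zero.

Thus $\bigoplus G_i$ is a pure sheaf with fixed Hilbert polynomial and bounded maximal slope. Such sheaves form a bounded family by Langer's theorem \cite[Thm.~4.4]{Lan04}. As $k$ is finite, this leaves finitely many possibilities for $\bigoplus G_i$, hence for the $G_i$.

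The crystal $T$ is an iterated extension of boundedly many $G_i$. It remains to see that $\mathrm{Ext}^1(G,G')$, computed in crystals, is finite for coherent sheaves $G,G'$ on $X_0$. Multiplication by $u$ on an extension defines an element of $\mathrm{Hom}(G,G')$. If this vanishes, $\theta$ defines an element of $\mathrm{Hom}(G,G'\otimes\Omega)$. If this vanishes too, the extension lies in $\mathrm{Ext}^1_{X_0}(G,G')$. All three groups are finite.
\end{proof}

\section{Frobenius pullback and semistability}

In this section, $\cE$ is a $\Lambda_n$-lattice such that $\cE/u$ is semistable of degree $0$, and $\cF:=\varphi^*\cE$. Since $ep^{n+1}\geq e+1$, the crystal $\cF/u^{e+1}$ is flat over $k[u]/u^{e+1}$.

\subsection{Descent of subcrystals}
On a chart, $\cF/u$ is the Frobenius pullback of $\cE/u$. It therefore carries the commuting operators
\[\partial_i(m\otimes f)=m\otimes\partial_if,\qquad N_i(m\otimes f)=\theta_i(m)\otimes f,\]
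where $\theta$ is the Higgs field of $\cE/u$. We have $\partial_i^p=\partial_i$, and $N_i$ is nilpotent.

\begin{Lemma}\label{l:stable}
Let $\cS\subseteq\cF/u^{e+1}$ be a subcrystal with image $S\subseteq\cF/u$. At any point where $(\cF/u^{e+1})/\cS$ is flat over $k[u]/u^{e+1}$, the module $S$ is stable under all $\partial_i$ and $N_i$.
\end{Lemma}
\begin{proof}
Let $B$ be as in (P2). We work modulo $p$, where $\xi=u^e$ and $\varphi(b)=b^p$. Let $I$ be the augmentation ideal of $B/p$. It has divided powers modulo $\xi$, so $b^p$ is divisible by $\xi$ for $b\in I$. We obtain a Frobenius-semilinear map
\[\psi\colon I\to B/(p,u),\qquad b\mapsto b^p/\xi,\]
which kills $uI$ and $I^2$. The element $\psi(t_i^{[p^j]})$ is a divided power polynomial in $t_i$ alone with coefficients in $k$. Let $c_j\in k$ be its linear coefficient.

We claim that $c_0\neq0$. In $D$ we have $1+\varphi(\xi)\varphi(t)=(1+\xi t)^p$. Write $\varphi(a)=a^p+p\delta(a)$, expand, and divide by $p$. This gives
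\[\delta(\xi)\,t^p\equiv\xi t\bmod(p,\xi^2).\]
As $\delta(\xi)$ is a unit, the claim follows.

The descent datum of $\cF$ is obtained by applying $\varphi$ to that of $\cE$. In \eqref{eq:strat}, the non-constant monomials other than the $t_i^{[p^j]}$ lie in $I^2$. The second structure map sends $f\in\wt R$ to $f+\xi\sum_i\partial_i(f)t_i$ modulo $\xi^2$. Hence the descent datum of $\cF/u^{e+1}$ is
\[s\mapsto s+u^e\Theta(\bar s),\qquad\Theta(\bar s):=\sum_i\Big(\partial_i(\bar s)\,t_i+\sum_{j\geq0}N_i^{p^j}(\bar s)\,\psi(t_i^{[p^j]})\Big),\]
where $\bar s\in\cF/u$ is the image of $s$. It preserves $\cS$. By the flatness assumption, it follows that $\Theta(S)\subseteq S\otimes B/(p,u)$.

Taking the coefficient of $t_i$, we see that $S$ is stable under $\partial_i+g(N_i)$, where $g(x)=\sum_jc_jx^{p^j}$. The two summands commute, and the second is nilpotent. So for large $m$, the $p^m$-th power of this operator is $\partial_i$. Thus $S$ is stable under $\partial_i$ and under $g(N_i)$. Since $c_0\neq0$, the operator $N_i$ is a polynomial in $g(N_i)$.
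\end{proof}

\begin{Proposition}\label{p:descent}
Assume that the flatness condition in Lemma~\ref{l:stable} holds at all points of codimension $\leq1$ in $X_0$. Then $\deg S\leq0$.
\end{Proposition}
\begin{proof}
We may ignore subsets of codimension $\geq2$. By Lemma~\ref{l:stable} and Cartier descent, $S$ is at the generic point of each component $Z$ the Frobenius pullback of a $\theta$-stable subspace of $\cE/u$. Let $S'_Z\subseteq\cE/\cJ_Z$ be the saturated subcrystal with this generic fibre. Then $F^*S'_Z$ is the saturation of the image of $S$ in $\cF/\cJ_Z$. Let $S'\subseteq\cE/u$ be the subcrystal of those sections that map into $S'_Z$ for all $Z$. We will show that $\deg S\leq p\deg S'$. This suffices, as $\cE/u$ is semistable.

Let $\eta$ be a generic point of an intersection $Z\cap Z'$ of two components. Choose a chart around $\eta$ with $s=1$ and write $x=x_1$, $y=x_0$. Let $A$ be the local ring of $\wt R/p$ at $\eta$. Then $u=xy$ and $\partial_1=x\partial_x-y\partial_y$.

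We first show that $S_\eta$ is free over $A/u$. It is torsionfree over a node, so it is a sum of copies of $A/u$, $A/x$ and $A/y$. It lifts to the module $\cS_\eta/u^2$, which is flat over $k[u]/u^2$. So its minimal free resolution lifts to a complex over $A/u^2$. If $A/x$ or $A/y$ occurred, the product of the first two lifted differentials would have an entry in $xy+u\mathfrak m_A$. This is non-zero in $A/u^2$, a contradiction. Since $X_0$ is connected, it follows that $S$ is locally free of constant rank $l$.

Let $c_\eta$ be the dimension of the kernel of $S\otimes\kappa(\eta)\to\cF\otimes\kappa(\eta)$. The operator $\partial_1$ acts linearly on these spaces and satisfies $\partial_1^p=\partial_1$. Hence $S_\eta$ has a basis of eigenvectors of $\partial_1$ of which $c_\eta$ vanish at $\eta$. Consider one of the latter, with eigenvalue $w$, and let $a,b\geq1$ be its orders of vanishing in $x$ and $y$ on the two branches. As $\cF_\eta/u$ has a basis killed by $\partial_1$, we have $a\equiv w\equiv-b\bmod p$. Therefore $a+b\geq p$. So the colengths at $\eta$ of $S|_Z$ in $F^*S'_Z$ and of $S|_{Z'}$ in $F^*S'_{Z'}$ add up to at least $pc_\eta$.

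Write $\deg_Z=c_1\cdot H^{d-1}$ for the usual degree on $Z$, and $\deg\eta$ for the degree of the closure of $\eta$. The exact sequence $0\to S\to\bigoplus_ZS|_Z\to\bigoplus_\eta S|_{\bar\eta}\to0$ yields
\[\deg S=\sum_Z\deg_ZS|_Z\leq p\Big(\sum_Z\deg_ZS'_Z-\sum_\eta c_\eta\deg\eta\Big).\]

On the other hand, the fibres of $S'_Z$ and $S'_{Z'}$ at $\eta$ intersect in dimension $\geq l-c_\eta$, because their Frobenius pullbacks both contain the image of $S\otimes\kappa(\eta)$. Their sum thus has dimension $\leq l+c_\eta$. This sum is the cokernel of $S'\to\bigoplus_ZS'_Z$ at $\eta$. Hence
\[\deg S'\geq\sum_Z\deg_ZS'_Z-\sum_\eta c_\eta\deg\eta.\qedhere\]
\end{proof}

\subsection{Modifications of bounded size}

\begin{Proposition}\label{p:bounded}
For each $r$ there is an integer $c$, independent of $n$ and $\cE$, with the following property. If $P(\cE/u)=P(\cF/u)=rP(\O_{X_0})$, then there is a lattice $u^c\cF\subseteq\cE'\subseteq\cF$ such that $\cE'/u$ is semistable.
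\end{Proposition}
\begin{proof}
The crystal $\cF/u$ is determined by $\cE/u$. By Proposition~\ref{p:finite}, there is therefore an integer $\beta\geq0$, depending only on $r$ and $(\fX,H)$, such that all quotients of $\cF/u$ have degree $\geq-\beta$. Set
\[g=(\beta+1)(e+1),\qquad\rho=r\,a_0(\O_{X_0}),\qquad c=\rho g.\]
We claim that every torsion quotient $T$ of $\cF$ has a quotient of degree $\leq\deg T$ that is killed by $u^c$ and is pure of dimension $d$ or zero.

We use induction on $a_0(T)$. Dividing by the sections with lower dimensional support does not increase the degree, so we may assume that $T$ is pure. Suppose that $u^cT\neq0$. The crystals $T_j:=u^jT/u^{j+1}T$ form a chain of quotients
\[\cF/u\twoheadrightarrow T_0\twoheadrightarrow T_1\twoheadrightarrow\dots,\]
and $1\leq a_0(T_j)\leq\rho$ for $j\leq c$. So $a_0(T_j)$ is constant and positive on some range $a\leq j<a+g$. On this range, $\deg T_j$ decreases in non-negative integer steps.

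Assume that $\deg T_a<0$. As all these degrees are $\geq-\beta$, there is an index $j$ in the range such that $T_j,\dots,T_{j+e}$ have the same rank and the same negative degree. The maps between them are then isomorphisms in codimension $\leq1$. This means that the quotient $u^jT/u^{j+e+1}T$ of $\cF/u^{e+1}$ is flat over $k[u]/u^{e+1}$ in codimension $\leq1$. Proposition~\ref{p:descent} now gives $\deg T_j\geq0$, a contradiction.

Hence $\deg T_a\geq0$. The kernel of $u$ on $u^aT$ has the same Hilbert polynomial as the cokernel $T_a$. Dividing $T$ by this kernel thus lowers $a_0(T)$ and does not increase $\deg T$. This proves the claim.

Quotients of $\cF/u^c$ have degree $\geq-c\beta$. By the claim, the degree therefore attains a minimum on the set of all torsion quotients of $\cF$, at some $T$ that is killed by $u^c$ and is pure or zero. Let $\cE'$ be the kernel of $\cF\to T$. It is a lattice by the depth lemma, and $\deg\cE'/u=0$ by \eqref{eq:indep}. For any quotient $Q$ of $\cE'/u$, the crystal $\cF/\ker(\cE'\to Q)$ has degree $\deg T+\deg Q$. By minimality, $\deg Q\geq0$.
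\end{proof}

\section{From crystals to representations}

\subsection{Periodicity}

\begin{Proposition}\label{p:periodic}
Let $\cE_0$ be a $\Lambda_0$-lattice such that $\cE_0/u$ is semistable and $P(\varphi^{n*}\cE_0/u)=rP(\O_{X_0})$ for all $n$. Then there are an integer $f\geq1$ and a $\Lambda_\infty$-lattice $\cM$ with the following properties.
\begin{enumerate}
\item $\cM[\frac1u]$ is locally free of rank $r$ and isomorphic to $\varphi^{f*}\cM[\frac1u]$.
\item For every $M$ there are an $m$ with $ep^m\geq M$ and a lattice $\cE_m\subseteq\varphi^{m*}\cE_0$ with torsion quotient such that $\cE_m/u^M\cong\cM/u^M$.
\end{enumerate}
\end{Proposition}
\begin{proof}
By Proposition~\ref{p:bounded} and \eqref{eq:indep}, we can inductively choose lattices
\begin{equation}\label{eq:chain}
u^c\varphi^*\cE_m\subseteq\cE_{m+1}\subseteq\varphi^*\cE_m
\end{equation}
with semistable reduction. By Proposition~\ref{p:finite}, there are $n$ with $ep^n\geq c+1$ and $f\geq1$ for which there is an isomorphism $\alpha_n\colon\cE_{n+f}/u^{c+1}\to\cE_n/u^{c+1}$. Set $M_n=c+1$ and $M_{m+1}=pM_m-c$. This sequence is strictly increasing, and $M_m\leq ep^m$.

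We keep $\cE_0,\dots,\cE_{n+f}$ and choose the later terms anew, together with isomorphisms
\[\alpha_m\colon\cE_{m+f}/u^{M_m}\to\cE_m/u^{M_m}\qquad(m\geq n).\]
Given $\alpha_m$, its pullback $\varphi^*\alpha_m$ identifies $\varphi^*\cE_{m+f}$ and $\varphi^*\cE_m$ modulo $u^{pM_m}$. Let $\cE_{m+f+1}\subseteq\varphi^*\cE_{m+f}$ be the subcrystal that corresponds to $\cE_{m+1}$. It again satisfies \eqref{eq:chain}. Since $u^{pM_m}\varphi^*\cE_m\subseteq u^{M_{m+1}}\cE_{m+1}$, and likewise for the index $m+f$, the map $\varphi^*\alpha_m$ induces $\alpha_{m+1}$.

Let $\cM$ be the inverse limit of the $\cE_m/u^{M_m}$ along the $\alpha_m$, for $m\in n+f\mathbb N$. It is a $\Lambda_\infty$-lattice and satisfies (2). The inclusions $\cE_{m+f}\subseteq\varphi^{f*}\cE_m$ have cokernels killed by $u^{c'}$, where $c'=c(1+p+\dots+p^{f-1})$. By construction, they intertwine $\alpha_{m+f}$ and $\varphi^{f*}\alpha_m$ modulo $u^{M_{m+f}}$. In the limit, we obtain a map $\cM\to\varphi^{f*}\cM$ whose cokernel is killed by $u^{c'}$. It is injective because both sides are torsionfree of rank $r$.

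Finally, on a chart the $r$-th Fitting ideal $J$ of $\cM[\frac1u]$ is now generated by $p^f$-th powers of its own elements. So $J=J^2$, and $J$ is generated by an idempotent. It is non-zero on every component, hence it is the unit ideal. This proves (1).
\end{proof}

\subsection{Realisation on the pro-\'etale site}\label{s:real}
Fix a system $\pi^\flat$ of $p$-power roots of $\pi$. Over the generic fibre of a chart, adjoining $p$-power roots of $x_1,\dots,x_d$ defines an affinoid perfectoid object of $X_{C,\proet}$. On it we have a Frobenius-equivariant map
\[\wt R\to\Ainf,\qquad u\mapsto[\pi^\flat],\quad x_i\mapsto[x_i^\flat],\]
where $x_0^\flat$ is determined by $x_0^\flat\cdots x_s^\flat=\pi^\flat$. For two choices of chart and roots, the images of the equations of a component differ by a unit. So these maps extend to the products in (P1). Consequently, any $\Lambda$-crystal defines a finitely presented $\Ainf\otimes_\fS\Lambda$-module on $X_{C,\proet}$.

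For $\Lambda=\Lambda_\infty$, this is an $\hO^{\flat+}$-module. For $\Lambda=\Lambda_m$, we use $\varphi^{-m}$ to identify $\Ainf/\varphi^m(\xi)$ with $\Ainf/\xi=\hO^+$. This sends $u$ to $\pi^{1/p^m}$. We write $V^+(\cE)$ for the resulting $\hO^+$-module, and $V(\cE):=V^+(\cE)\tf$. With this convention, $V^+(\varphi^*\cE)=V^+(\cE)$.

\begin{Theorem}\label{t:crystal}
Let $\cE_0$ be as in Proposition~\ref{p:periodic}. Then $\cE_0\tf$ is locally free, and $V(\cE_0)$ is the pro-\'etale vector bundle of a continuous representation of $\pi_1(X_C)$ on $C^r$.
\end{Theorem}
\begin{proof}
Set $V=V(\cE_0)$ and $q=p^f$. Let $W^+$ be the $\hO^{\flat+}$-module defined by $\cM$. Then $W^+[\frac1u]$ is a vector bundle isomorphic to its pullback along $\varphi^f$. By Katz's equivalence \cite[Prop.~4.1.1]{Kat} and tilting, it is of the form $\mathbb L\otimes_{\F_q}\hO^\flat$ for an $\F_q$-local system $\mathbb L$. Let $Y\to X_C$ be a connected finite \'etale cover that trivialises $\mathbb L$. As $Y$ is quasi-compact, we can clear denominators to obtain $r$ sections of $W^+$ over $Y$ whose span contains $u^bW^+$ for some $b$.

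Apply Proposition~\ref{p:periodic}.(2) with $M=b+1$. Set $V_m=V^+(\cE_m)$ and $\varpi=\pi^{1/p^m}$. Then $V_m\tf=V$, and $V_m/\varpi^{b+1}$ is identified with $W^+/u^{b+1}$. Our sections thus give sections of $V_m/\varpi^{b+1}$ over $Y$. Lift them locally to sections $v_1,\dots,v_r$ of $V_m$. The quotient $Q$ of $V_m$ by their span satisfies $\varpi^bQ=\varpi^{b+1}Q$. So $\varpi^bQ=0$ by Nakayama's Lemma.

In particular, $V$ is locally generated by $r$ sections. Hence the torsionfree rank $r$ module $\cE_0\tf$ has fibres of dimension $\leq r$ on each chart, so it is locally free, and the $v_i$ form a basis of $V$. Other lifts differ from the $v_i$ by sections of $\varpi^{b+1}V_m$, and these lie in $\varpi\sum\hO^+v_i$. The spans of the $v_i$ in $V$ therefore glue to a locally free $\hO^+$-lattice $V^\circ\subseteq V|_Y$ such that $V^\circ/\varpi$ is trivial.

We conclude by a standard argument, compare \cite{Wur}. Let $\wt X=\varprojlim Y'$ be the universal pro-finite-\'etale cover of $Y$. By the Primitive Comparison Theorem \cite[Thm.~5.1]{Sch}, the module $H^1(\wt X,\hO^+/\varpi)$ is almost isomorphic to $\varinjlim H^1(Y',\F_p)\otimes\O_C/\varpi=0$. By d\'evissage and completeness, the map
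\[H^0(\wt X,V^\circ)\to H^0(\wt X,V^\circ/\varpi)\]
is thus almost surjective. We can therefore lift $\varpi^{1/p}$ times a basis of $V^\circ/\varpi$, and this gives a basis of $V$ over $\wt X$. By \cite[Thm.~5.2]{HeuLB}, the pro-\'etale vector bundles that become trivial on $\wt X$ are those attached to continuous representations.
\end{proof}

\section{Higgs sheaves and connections}

\subsection{Proof of Theorem~\ref{t:higgs}}
Let $(N,\theta)$ be as in the theorem. We first attach a crystal to it.

Fix a finite cover by charts $\Spf R_\alpha$. The ring $(\fS/\xi^2)\tf$ is canonically a $K$-algebra. There is a unique continuous $K$-algebra section $\iota_\alpha\colon R_\alpha\tf\to(\wt R_\alpha/\xi^2)\tf$ that preserves $x_1,\dots,x_d$. On the product $B_{\alpha\beta}$ of two charts, we have $\iota_\beta-\iota_\alpha=\xi D_{\alpha\beta}$ for a derivation
\[D_{\alpha\beta}\in\Omega^\vee\otimes(B_{\alpha\beta}/\xi)\tf.\]
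These derivations form an additive cocycle, and $D_{\alpha\alpha}=\sum t_i\partial_i$. Choose $a$ such that all $p^{a-2}D_{\alpha\beta}$ are integral.

As $\theta$ is nilpotent, $N$ has a $\pi$-torsionfree coherent model $\cN$ that is stable under $p^{-a}\langle\theta,\Omega^\vee\rangle$. After replacing $\cN$ by $\cN^{\vee\vee}\cap N$, the reduction $\cN/\pi$ is pure. The maps $\exp\langle\theta,D_{\alpha\beta}\rangle$ are then integral and congruent to $1$ modulo $p$. They make $\cN$ into a $\Lambda_0$-lattice $\cE(\cN)$ with $\cE(\cN)/u=\cN/\pi$. Via \S\ref{s:real}, the $\iota_\alpha$ define local sections of $L_{\mathbb X}$, so
\[V(\cE(\cN))=V(N,\theta).\]
By Lemma~\ref{l:RR}, we have $P(\varphi^{n*}\cE(\cN)/u)=\rk N\cdot P(\O_{X_0})$ for all $n$. In view of \eqref{eq:indep} and Theorem~\ref{t:crystal}, the following version of Langton's theorem finishes the proof.

\begin{Lemma}
There is a lattice $\cE_0\subseteq\cE(\cN)$ with torsion quotient such that $\cE_0/u$ is semistable.
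\end{Lemma}
\begin{proof}
Suppose not. Set $\cE^0=\cE(\cN)$. Inductively, let $B_i\subseteq\cE^i/u$ be the maximal destabilising subcrystal, let $Q_i$ be the quotient, which is pure, and set $\cE^{i+1}=\ker(\cE^i\to Q_i)$. We have exact sequences
\[0\to Q_i\to\cE^{i+1}/u\to B_i\to0.\]
So the slope of $B_{i+1}$ is at most that of $B_i$, with equality only if $B_{i+1}\to B_i$ is injective. These slopes are positive and lie in a discrete set. Hence for large $i$, the maps $B_{i+1}\to B_i$ and $Q_i\to Q_{i+1}$ are injective, with cokernels supported in codimension $\geq2$. On each chart, the $Q_i$ then form an ascending chain inside a fixed double dual. So the maps $Q_j\to Q_{j+1}$ are isomorphisms for all $j\geq i$, if $i$ is large enough.

It follows that $\cE^i/\cE^{i+m}$ is flat over $\Lambda_0/u^m$ with reduction $Q_i$. The kernel $\mathcal B$ of the map $\cE^i\to\varprojlim_m\cE^i/\cE^{i+m}$ is thus a subcrystal with $\mathcal B/u=B_i$. On each chart, $\mathcal B\tf$ is a $\theta$-stable submodule of $N$. The transition maps $\exp\langle\theta,D_{\alpha\beta}\rangle$ preserve such submodules, so these glue to a Higgs subsheaf $N'\subseteq N$. By \eqref{eq:indep}, we have $\deg N'=\deg B_i>0$. This contradicts semistability.
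\end{proof}

\subsection{Proof of Theorem~\ref{t:filtration}}

\begin{Lemma}\label{l:chern}
A vector bundle $E$ on $X$ with an integrable connection has vanishing Chern numbers.
\end{Lemma}
\begin{proof}
After an unramified extension of $K$, we may assume that all $Z$ are geometrically connected and that $\fX$ has an $\O_K$-point $x$.

For a formal scheme with smooth generic fibre, there is a natural multiplicative map from the convergent cohomology of the special fibre \cite{Ogu} to the de Rham cohomology of the generic fibre. Locally, one embeds the formal scheme into a smooth one and restricts forms from the tube. Since $X_0$ is proper, we obtain a ring homomorphism
\[\mathrm{sp}\colon H^*_\rig(X_0/K)\to H^*_\dR(X).\]
On both sides, Gillet's construction \cite[\S2]{Gil} defines the Chern character of a perfect complex by pulling back universal classes from $B_\bullet\mathrm{GL}_n$. As $\mathrm{GL}_n$ is smooth, these are the same classes in both theories. Hence $\mathrm{sp}(\ch(\mathcal G|_{X_0}))=\ch(\mathcal G|_X)$ for every perfect complex $\mathcal G$ on $\fX$.

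The trace maps of the components identify $H^{2d}_\rig(X_0/K)$ with $\bigoplus_ZK$. So there are classes $w_Z\in H^{2d}_\dR(X)$ such that $\mathrm{sp}(\gamma)=\sum_Z(\int_Z\gamma)\,w_Z$ in degree $2d$. Since $\O_\fX(Z')$ is trivial on $X$, we have
\[\sum_Z(Z\cdot Z'\cdot H^{d-1})\,w_Z=0\quad\text{for all }Z'.\]
Up to sign, the matrix of this system is the Laplacian of a connected graph with positive weights. Thus all $w_Z$ are equal to one class $w$. Taking $\mathcal G=\O_x$ shows that $w$ is the class of a point, which is non-zero by Poincar\'e duality \cite{LLZ}.

Let $\mathcal G$ be a $\pi$-torsionfree model of $E$, and let $i\geq1$. By Chern--Weil theory, $\ch_i(E)=0$ in $H^{2i}_\dR(X)$. It follows that $\sum_Z\int_Z\ch_i(\mathcal G/\pi)\gamma=0$ for every $\gamma\in H^*_\rig(X_0/K)$. As $X_0$ is a local complete intersection, $\Td(X_0)$ is the Todd class of its virtual tangent bundle applied to $\sum_Z[Z]$ \cite[Cor.~18.3.1]{Ful}. This gives the claim.
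\end{proof}

Let $(E,\nabla)$ be a vector bundle with integrable connection on $X$. Consider the finite filtrations $E=E^0\supseteq E^1\supseteq\dots$ by saturated subsheaves such that $\nabla E^i\subseteq E^{i-1}\otimes\Omega^1_X$, and set
\[\lambda(E^\bullet)=\sum_{i\geq1}\deg E^i.\]
If $E^i=E^{i-1}$, then $E^i$ is a vector bundle with integrable connection, so it has degree $0$ by Lemma~\ref{l:chern}. We can then delete this repetition without changing $\lambda$. The degrees of saturated subsheaves of $E$ are bounded above, as they have models whose reductions embed into that of a fixed model of $E$. Hence $\lambda$ attains a maximum, say at $E^\bullet$.

Let $(N,\theta)$ be the graded Higgs sheaf of $E^\bullet$. It is torsionfree and nilpotent, and it has vanishing Chern numbers by Lemma~\ref{l:chern}. Suppose that $N'\subseteq N$ is a Higgs subsheaf of positive degree. After passing to leading terms and saturating, we may assume that $N'=\bigoplus N'^{\,i}$ is graded and saturated. Following \cite{Sim}, let $\wt E^{i+1}\subseteq E^i$ be the preimage of $N'^{\,i}$. This defines another filtration of the same kind, with $\lambda(\wt E^\bullet)=\lambda(E^\bullet)+\deg N'$, a contradiction.

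Thus $(N,\theta)$ is semistable. By Theorem~\ref{t:higgs}, it is locally free and comes from a representation.\qed

\subsection{Proof of Main Theorem}
Assume that $\pi_1(X_C)$ has no non-trivial continuous representation on $C^r$, where $r\geq1$. Let $(E,\nabla)$ have rank $r$, and let $(N,\theta)$ be the graded Higgs bundle from Theorem~\ref{t:filtration}. Then $V:=V(N,\theta)$ is trivial.

We claim that $\theta=0$. The iterated kernels of $\theta$ define a filtration of $N$ with graded pieces $G_i$, and a filtration $V_\bullet$ of $V$. We restrict to the dense open subspace where all $G_i$ are locally free, so that $V_i/V_{i-1}=\nu^*G_i$. Let $v$ be a section of $V_i$ with $i\geq2$, and let $g$ be its image, which is a section of $G_{i,C}$. Up to sign, the torsor of lifts of $g$ to $V_i/V_{i-2}$ is the pushout of $L_{\mathbb X}$ along $\theta(g)$. By \cite[Prop.~2.15]{Heu}, the Hodge--Tate map sends this pushout to $\theta(g)$. But the torsor is trivialised by $v$, so $\theta(g)=0$. Since $\theta\colon G_i\to G_{i-1}\otimes\Omega^1_X$ is injective, we have $g=0$. Thus all global sections of $V$ lie in $V_1$. As they generate $V$, the claim follows.

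We now have $V=\nu^*N$, so $N_C$ is trivial, and hence so are $N$ and its direct summands $E^i/E^{i+1}$. Moreover, $\pi_1(X_C)$ has no non-trivial continuous character, so $H^1(X_C,\Q_p)=0$. The Hodge--Tate decomposition \cite[Cor.~1.8]{Sch} gives
\[H^1(X,\O_X)=0\quad\text{and}\quad H^0(X,\Omega^1_X)=0.\]
The first equation shows that $E\cong\O_X^r$. The second shows that $d$ is the only connection on this bundle. This proves Theorem~\ref{t:main}.\qed

\end{document}
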